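# Covering semidefinite programs: nearly-linear time on graphs, inherently sequential in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive linear programs and packing semidefinite programs (SDPs) can be approximated in polylogarithmically many parallel iterations, whatever their width. Whether the same holds for covering SDPs and mixed packing–covering SDPs has been open. We show that it does not, unless every problem in P is solvable in polylogarithmic space.

Following Orecchia, Sachdeva and Vishnoi, we replace a matrix of large norm by its resolvent. This removes the width and reduces a covering SDP to logarithmically many regression problems of $\ell_1$ type. On graphs we solve these in nearly-linear time, which gives a nearly-linear time approximation scheme for maximizing algebraic connectivity. In general we show that they encode arbitrary sequential computation. The same construction shows that $\ell_p$ regression is hard to approximate in parallel for every rational $p\ne2$ and for $p=\infty$.

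## 1. Introduction

Given positive semidefinite (PSD) matrices $P_i,C_i$ for $i=1,\dots,d$, the *mixed packing–covering SDP* asks for the least $\mu$ such that some $x\ge0$ satisfies $\sum x_iP_i\preceq\mu I$ and $\sum x_iC_i\succeq I$. The *covering SDP* with an $n\times n$ PSD target $M$ is

$$\mathrm{OPT}=\min\Big\{\sum_i x_i\ :\ x\ge0,\ \ C(x):=\sum_i x_iC_i\succeq M\Big\}.\tag{1}$$

For $M=I$, this is the mixed problem with every $P_i$ equal to the scalar $1$. Its *width* is then $\rho=\mathrm{OPT}\cdot\max_i\lambda_{\max}(C_i)$.

**The open problem.** Can these programs be $(1+\varepsilon)$-approximated in $\mathrm{poly}(\log(nd\rho),1/\varepsilon)$ parallelizable iterations?

### Previous results

The answer is yes for positive linear programs, including mixed ones [LN, You, MRWZ], and for packing SDPs [JY, ALO, PTZ]. The general question was posed in [MRWZ, PTZ]. Jambulapati, Lee, Li, Padmanabhan and Tian [JLLPT] announced a positive answer. They later reported an error in the iteration bound and restated the question as "an important open problem". It is recorded as open, even for pure covering, in [JLMSST] and in September 2026 in [Ovs, §5.5.2].

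The known iteration bounds for (1) are polynomial in the width [AK, IPS] or in the dimension. For example, Elbassioni and Makino [EM] use $\tilde O(n/\varepsilon^2)$ iterations, each involving a matrix inversion.

Regression is in a similar state. With $m$ rows, approximate $\ell_1$ and $\ell_\infty$ regression take about $m^{1/3}$ linear system solves [EV]. For $p>2$, $\ell_p$ regression takes about $m^{(p-2)/(3p-2)}$ solves [AKPS], and there $m$ can be replaced by the number of columns [JLS].

General linear programming is P-complete [DLR], even to approximate [Ser, KRRe]. Those reductions use inequality constraints that must hold exactly or almost exactly. They do not give a constant-factor gap for (1) or for minimizing a norm.

### New results

Let polyL be the class of problems solvable in polylogarithmic space. Equivalently, these are the problems solvable in polylogarithmic parallel time with quasi-polynomially many processors [Bor]. By padding, $\mathrm P\subseteq\mathrm{polyL}$ implies $\mathrm{EXP}=\mathrm{PSPACE}$.

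**Theorem 1.** *Fix $\nu<1$. Every language in* P *reduces, in deterministic polylogarithmic space, to approximating the value of each problem below within a factor $2^{(\log N)^\nu}$, where $N$ is the length of the instance.*

*(a) The covering SDP (1) with $M=I$, rank-one $C_i$, and $\rho\le\mathrm{poly}(N)$.*

*(b) The regression problem $\min_x\|Ax-b\|_p$, for $p=\infty$ or any fixed rational $p\ge1$ other than $2$.*

Matrix products, inverses and exponentials, computed to polynomially many bits, take polylogarithmic space. So do polylogarithmically many iterations of such steps. Hence **the open problem has a negative answer unless $\mathrm P\subseteq\mathrm{polyL}$**. A complexity assumption is unavoidable, because these problems can be approximated in polynomial time. The exception $p=2$ is also necessary, because least squares is in NC.

The next theorem locates the difficulty. Write $C_i=A_iA_i^\top$ and $M=QQ^\top\neq0$ with $Q\in\mathbb R^{n\times r}$. Unsubscripted norms are Euclidean or Frobenius. For $B\in\mathbb R^{r\times r}$ define

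$$\mathrm{reg}(B)=\min\Big\{\sum_i\|F_i\|\ :\ \sum_iA_iF_i=QB\Big\}.\tag{2}$$

**Theorem 2.** *For $0<\varepsilon\le1$, any feasible instance of (1) can be $(1+\varepsilon)\alpha^2$-approximated in $O(\varepsilon^{-2}\log 2r)$ iterations, regardless of its width. Each iteration uses one matrix exponential, one pseudoinverse, and one $\alpha$-approximate solution of (2).*

For a graph $G$ with edge weights $w$, let $L_G(w)$ be its Laplacian. Let $\Pi=I-\frac1n\mathbf 1\mathbf 1^\top$.

**Theorem 3.** *Let $G$ be a connected graph on $n$ vertices with edge costs $c_e\in[1,n^{O(1)}]$. Let $M$ be either $\Pi$ or the Laplacian of a weighted graph on the same vertices, and let $m$ be the total number of input edges. In $m\cdot\mathrm{poly}(\log n,1/\varepsilon)$ arithmetic operations one can find, with high probability, weights $w\ge0$ with $L_G(w)\succeq M$ whose cost $\sum c_ew_e$ is within a factor $1+\varepsilon$ of the minimum.*

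For $M=\Pi$ this maximizes $\lambda_2(L_G(w))$ under a budget. That is Fiedler's absolute algebraic connectivity [Fie] and the fastest mixing Markov process problem, whose dual is maximum variance unfolding [SBXD]. Its width is polynomial in $n$ already for a path. To my knowledge, no nearly-linear time approximation scheme was known.

### The idea

Orecchia, Sachdeva and Vishnoi [OSV] run matrix multiplicative weights on matrices $A$ of very large norm. They avoid paying for the norm by working with low-degree polynomials in the resolvent $(I+A/k)^{-1}$, which has norm at most $1$ and can be applied by a linear system solver.

In [JLLPT], such solvers make each iteration fast. Here the resolvent reduces the *number* of iterations. The constraint $C(x)\succeq I$ is equivalent to

$$(I+C(x))^{-1}\preceq\tfrac12I .$$

The left side is convex in $x$ and lies between $0$ and $I$, so the new constraint has constant width. The remaining subproblem is (2). Section 3 solves it on graphs. Section 4 shows, by a separate construction, that it is hard in general. Auxiliary notation is local to each section.

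## 2. Removing the width

Define the resolvent $R(x)=Q^\top(QQ^\top+C(x))^+Q$. Since $Qv$ lies in the range of $QQ^\top+C(x)$,

$$v^\top R(x)v=\max_z\Big[\,2\langle Qv,z\rangle-\|Q^\top z\|^2-\sum_ix_i\|A_i^\top z\|^2\Big].\tag{3}$$

Parts (c) and (d) below are versions of Elfving's theorem on optimal designs [Elf]; see also [DS, Sag].

**Lemma 4.**

*(a) $0\preceq R(x)\preceq I$, and $R$ is convex in $x$ in the PSD order.*

*(b) If $R(x)\preceq\theta I$ with $\theta>0$, then $C(x)\succeq(1/\theta-1)M$.*

*(c) Let $B\ne0$ and let $F$ be feasible for (2). If*

$$x_i\ge\|F_i\|\cdot\sum_j\|F_j\|\Big/\|B\|^2\quad\text{for all }i,\tag{4}$$

*then $\langle BB^\top,R(x)\rangle\le\frac12\|B\|^2$.*

*(d) $\mathrm{reg}(B)^2\le\mathrm{OPT}\cdot\|B\|^2$.*

*Proof.* (a) The right side of (3) lies in $[0,\|v\|^2]$ and is a maximum of affine functions of $x$.

(b) Given $z$, take $v=Q^\top z/\theta$ in (3). This gives $(2/\theta-1)\|Q^\top z\|^2-z^\top C(x)z\le\|Q^\top z\|^2/\theta$.

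(c) Omitting terms with $F_i=0$, (4) gives $\sum\|F_i\|^2/x_i\le\|B\|^2$. Apply (3) to each column of $B$, and write $2QB=QB+\sum A_iF_i$:

$$\begin{aligned}\langle BB^\top,R(x)\rangle&=\max_Z\Big[\langle B,Q^\top Z\rangle-\|Q^\top Z\|^2+\sum_i\big(\langle F_i,A_i^\top Z\rangle-x_i\|A_i^\top Z\|^2\big)\Big]\\&\le\frac{\|B\|^2}4+\sum_i\frac{\|F_i\|^2}{4x_i}\le\frac{\|B\|^2}2 .\end{aligned}$$

(d) Let $x$ be optimal and $C=C(x)$. From $C\succeq QQ^\top$ we get $CC^+Q=Q$ and $Q^\top C^+Q\preceq I$. So $F_i=x_iA_i^\top C^+QB$ is feasible. By Cauchy–Schwarz,

$$\Big(\sum\|F_i\|\Big)^2\le\sum x_i\cdot\sum x_i\|A_i^\top C^+QB\|^2=\mathrm{OPT}\cdot\langle B,Q^\top C^+QB\rangle\le\mathrm{OPT}\cdot\|B\|^2.\qquad\square$$

**Proof of Theorem 2.** Let $0<\eta\le1/20$ and $T=\lceil\eta^{-2}\ln 2r\rceil$. We allow inexact steps, for use in Section 3. For $t=1,\dots,T$:

1. Let $W_t=\exp(\eta\sum_{s<t}R_s)$. Take any $B_t$ with $(1-\eta)W_t\preceq B_tB_t^\top\preceq W_t$.
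2. Solve (2) for $B_t$ within a factor $\alpha$. Define $x^t$ by equality in (4).
3. Take any symmetric $R_t$ with $(1-\eta)R(x^t)\preceq R_t\preceq R(x^t)$.

By Lemma 4(d), each $x^t$ has cost at most $\alpha^2\,\mathrm{OPT}$. By Lemma 4(c),

$$\langle W_t,R_t\rangle\le\frac{\langle B_tB_t^\top,R(x^t)\rangle}{1-\eta}\le\frac{\operatorname{tr}W_t}{2(1-\eta)}.$$

Since $0\preceq R_t\preceq I$, we have $e^{\eta R_t}\preceq I+\eta(1+\eta)R_t$. The Golden–Thompson inequality $\operatorname{tr}e^{X+Y}\le\operatorname{tr}(e^Xe^Y)$ now gives

$$\operatorname{tr}W_{t+1}\le\Big(1+\frac{\eta(1+\eta)}{2(1-\eta)}\Big)\operatorname{tr}W_t .$$

Hence $\eta\,\lambda_{\max}(\sum_tR_t)\le\ln r+T\frac{\eta(1+\eta)}{2(1-\eta)}$. By convexity, the average $\bar x$ of the $x^t$ satisfies

$$R(\bar x)\preceq\frac1{1-\eta}\Big(\eta+\frac{1+\eta}{2(1-\eta)}\Big)I\preceq\Big(\frac12+3\eta\Big)I .$$

By Lemma 4(b), $\frac{1+6\eta}{1-6\eta}\bar x$ is feasible. Take $\eta=\varepsilon/20$. $\square$

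## 3. Graphs

Put $x_e=c_ew_e$. Let $A$ have column $(\mathbf 1_u-\mathbf 1_v)/\sqrt{c_e}$ for each edge $e=uv$, so that $C(x)=L_G(w)$. Take $Q$ to be $\Pi$ or the weighted incidence matrix of the target graph. In this section $\tilde O$ hides $\mathrm{poly}(\log n,1/\eta)$.

Write $\|F\|_{1,2}$ and $\|F\|_{\infty,2}$ for the sum and the maximum of the row norms of $F$. These norms are dual. Problem (2) becomes $\min\{\|F\|_{1,2}:AF=QB\}$.

We use three known tools.

- **Solver [ST].** Let $X$ be a Laplacian with $O(m)$ edges, or the identity plus such a Laplacian. In time $\tilde O(m)$ one can build, with high probability, a symmetric linear operator $Y$ with $(1-\eta)X^+\preceq Y\preceq X^+$. It can be applied in time $\tilde O(m)$.
- **$\ell_1$-oblivious routing [RGHZL]**, for the edge lengths $\sqrt{c_e}$. In time $\tilde O(m)$ one can build a linear map $\Gamma$ with $A\Gamma b=b$ for all $b\perp\mathbf 1$ and $\|\Gamma Af\|_1\le\kappa\|f\|_1$ for all $f$, where $\kappa=\mathrm{polylog}\,n$. Both $\Gamma$ and $\Gamma^\top$ can be applied in time $\tilde O(m)$.
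- **Johnson–Lindenstrauss.** Multiplying a matrix with $O(m)$ rows by $\tilde O(\zeta^{-2})$ Gaussian vectors gives all its row norms within a factor $1\pm\zeta$, with high probability. We use fresh vectors for every estimate.

The next lemma adapts Sherman's boosting method [She] to matrices that are too large to write down.

**Lemma 5.** *Let $D\ne0$ have columns orthogonal to $\mathbf 1$, and suppose $g\mapsto Dg$ takes time $\tilde O(m)$. Let $\mu=\min\{\|F\|_{1,2}:AF=D\}$. In time $\tilde O(m)$ one can build, with high probability, a matrix $F$ with $AF=D$ and $\|F\|_{1,2}\le(1+O(\eta))\mu$, represented so that $g\mapsto Fg$ takes time $\tilde O(m)$.*

*Proof.* Let $F^*$ be optimal, $J=I-\Gamma A$ and $K=\kappa+1$. Then $AJ=0$ and $F^*=\Gamma D+JF^*$. The columns of $J$ and of $\Gamma A$ have $\ell_1$ norm at most $K$. Therefore

$$\|J^\top S\|_{\infty,2}\le K\|S\|_{\infty,2}\ \text{ for all } S,\qquad \mu\le\|\Gamma D\|_{1,2}=\|\Gamma AF^*\|_{1,2}\le K\mu .$$

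Estimate $\|\Gamma D\|_{1,2}$ and rescale $D$ so that $1/(2K)\le\mu\le1$.

For a matrix $Z$ with rows $Z_e$, let $h_e=\sqrt{1+\|Z_e\|^2}$ and $\Psi(Z)=\ln\sum_e\exp(h_e)$. Row $e$ of $\nabla\Psi(Z)$ is

$$\frac{\exp(h_e)}{h_e\sum_f\exp(h_f)}\,Z_e,\tag{5}$$

so $\|\nabla\Psi(Z)\|_{1,2}\le1$. Along a direction $\Delta$ we have $|h_e'|\le\|\Delta_e\|$ and $h_e''\le\|\Delta_e\|^2$. Thus $\Psi''\le\max_e\big(h_e''+(h_e')^2\big)\le2\|\Delta\|_{\infty,2}^2$, and

$$\Psi(Z+\Delta)\le\Psi(Z)+\langle\nabla\Psi(Z),\Delta\rangle+\|\Delta\|_{\infty,2}^2.\tag{6}$$

Set $\xi=\eta/K^2$, $\gamma=\eta/K^3$, $\tau=\lceil K^4(1+\ln m)/\eta^2\rceil$ and $Z_1=0$. For $t=1,\dots,\tau$:

1. Estimate the row norms of $Z_t$ to additive error $\xi$. Let $U_t$ be given by (5), with these estimates in the scalar factors.
2. Let $F_t=\Gamma D+JU_t$.
3. Form $S_t$ by dividing each nonzero row of $F_t$ by an upper estimate of its norm, accurate to a factor $1+\eta$.
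4. Let $Z_{t+1}=Z_t-\gamma J^\top S_t$.

The scalar factors in step 1 are correct within $e^{\pm3\xi}$, so $\|U_t-\nabla\Psi(Z_t)\|_{1,2}\le4\xi$. Also $\|S_t\|_{\infty,2}\le1$. By (6),

$$\Psi(Z_{t+1})\le\Psi(Z_t)-\gamma\langle S_t,JU_t\rangle+4\xi\gamma K+\gamma^2K^2 .$$

At the two ends, $\Psi(Z_1)\le1+\ln m$ and

$$\Psi(Z_{\tau+1})\ge\|Z_{\tau+1}\|_{\infty,2}\ge\langle F^*,Z_{\tau+1}\rangle=-\gamma\sum_t\langle S_t,JF^*\rangle .$$

Since $J(U_t-F^*)=F_t-F^*$, summing over $t$ gives

$$\frac1\tau\sum_t\langle S_t,F_t-F^*\rangle\le\frac{1+\ln m}{\gamma\tau}+4\xi K+\gamma K^2\le\frac{6\eta}K\le12\eta\mu .$$

Now $\langle S_t,F^*\rangle\le\mu$ and $\langle S_t,F_t\rangle\ge\|F_t\|_{1,2}/(1+\eta)$. So the average $F$ of the $F_t$ satisfies $AF=D$ and $\|F\|_{1,2}\le(1+\eta)(1+12\eta)\mu$.

We store only the diagonal scalings of steps 1 and 3. To multiply any iterate by a vector $g$, compute $Dg$ and replay the steps on vectors. This takes time $\tilde O(m)$. The rows of $Z_t$ have norm at most $\tau\gamma K$, so relative accuracy $\xi/(\tau\gamma K)$ suffices in step 1. All estimates together therefore need $\tilde O(1)$ products. $\square$

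**Proof of Theorem 3.** Run the algorithm of Theorem 2, keeping every matrix as an operator.

In step 3, take $R_t=Q^\top YQ$, where $Y$ is the solver for $M+C(x^t)$. If $M=\Pi$, use the solver for $I+C(x^t)$, since then $R(x)=\Pi(I+C(x))^{-1}\Pi$.

In step 1, the matrix $X=\frac\eta2\sum_{s<t}R_s$ has spectrum in $[0,\eta T/2]$. On that interval, the Taylor polynomial of $e^x$ of degree $O(\eta T+\log(1/\eta))$ lies between $(1-\eta/2)e^x$ and $e^x$. Let $B_t$ be this polynomial in $X$. As in [OSV], it is a low-degree polynomial in resolvents, so it can be applied in time $\tilde O(m)$.

In step 2, apply Lemma 5 to $D=QB_t$. Define $x^t$ from upper estimates of the row norms of $F$ and a lower estimate of $\|B_t\|$. Then (4) still holds, and the cost grows by a factor $1+O(\eta)$.

There are $\tilde O(1)$ iterations. Take $\eta$ to be a small constant multiple of $\varepsilon$. $\square$

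## 4. Hardness

We reduce from circuit evaluation, which is P-complete under logspace reductions [Lad]. The circuit has $n=2^m$ gates, with values

$$z_1=0,\qquad z_t=1-z_{a(t)}z_{b(t)}\quad\text{where } a(t),b(t)<t .$$

The question is whether $z_n=1$. We identify gate indices with strings in $\{0,1\}^m$.

The plan is to follow a short random fingerprint of the computation through a chain of steps, each of which is reversible or nearly so. The table of true fingerprints yields a primal solution when $z_n=1$ and a dual certificate when $z_n=0$.

Checking an encoded computation step by step is an idea from no-signaling proofs [KRRo, KRRe]. Those arguments use nonnegative probabilities. A norm cannot enforce nonnegativity, so we need two-sided error bounds, and reversibility provides them. The recursion in Lemma 6 follows Bennett's compute–copy–uncompute method [Ben]. The fingerprints have the form of matrix product states.

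Fix $p\in(2,\infty]$ and let $1/p+1/p'=1$. Let $q$ be a prime, chosen later, and let $\mathbb F=\mathbb F_q$. Set

$$k=\lceil3/(p-2)\rceil,\quad\delta=(2/q)^{1/p}\qquad\text{if }p<\infty,$$

and $k=1$, $\delta=1/q$ if $p=\infty$. Implied constants may depend on $p$.

### 4.1 Sketches and links

A *seed* specifies matrices $U_1,\dots,U_m,V_1,\dots,V_m\in\mathbb F^{k\times2k}$. Each is given as a product

$$G_kG_{k+1}\cdots G_{2k-1},\qquad G_\ell\in\mathbb F^{\ell\times(\ell+1)},$$

with its own $k$ *factors*. Formally, the seed is the list of all $2mk$ factors, and every such list is allowed. The number of seeds is $S=q^{O(m)}$. Dependence on $U_j$ or $V_j$ always means dependence on its factors.

A *sketch* is a function $\sigma$ from seeds to a set $\mathbb F^L$, its *alphabet*. We call $L$ its length. A *link* joins a source sketch $\sigma$ to a target sketch $\sigma'(s)=\Phi(s,\sigma(s))$. There are two kinds.

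- **Relabeling.** The map $\Phi(s,\cdot)$ is injective for every seed $s$. We put $[s]=\{s\}$.
- **Hashing by a factor $G\in\mathbb F^{\ell\times(\ell+1)}$.** The source is a pair $(\omega,X)$ that does not depend on $G$, where $X$ is a matrix with $\ell+1$ rows and at most $k+1$ columns. The map is $\Phi(s,(\omega,X))=(\omega,GX)$. We let $[s]$ be the set of seeds that agree with $s$ outside $G$.

In both cases the source is constant on each class $[s]$. Write $\sigma\sim\sigma'$ if the two sketches are joined by a chain of links, each used in either direction. The *description* of a link consists of its direction, its alphabets, the map $\Phi$ and the classes $[s]$. It does not include the sketches themselves.

Rearranging entries is a relabeling, and so is appending a function of the present entries. If $U$ is one of the $U_j$ or $V_j$, then $k$ hashing links give

$$(\omega,X)\sim(\omega,UX),\tag{7}$$

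provided $(\omega,X)$ does not depend on $U$, and $X$ has $2k$ rows and at most $k+1$ columns.

### 4.2 Reading a coordinate from a fingerprint

Split $U_j=[U_j^0\mid U_j^1]$ and $V_j=[V_j^0\mid V_j^1]$ into $k\times k$ blocks. Let $\mathbf e$ be the first unit vector of $\mathbb F^k$. For $u\in\{0,1\}^m$ define column vectors

$$l_j(u)=U_j^{u_j}\cdots U_1^{u_1}\mathbf e,\qquad r_j(u)=V_{j+1}^{u_{j+1}}\cdots V_m^{u_m}\mathbf e,$$

with $l_0=r_m=\mathbf e$. For a vector $z\in\mathbb F^n$, an address $a\in\{0,1\}^m$ and $0\le j\le m$, define the sketches

$$H_j=\sum_uz_u\,l_j(u)\,r_j(u)^\top,\qquad h_j=\sum_{u:\ u_{>j}=a_{>j}}z_u\,l_j(u).$$

Here $u_{>j}=(u_{j+1},\dots,u_m)$. Note that $h_m=H_m\mathbf e$ and $h_0=z_a\mathbf e$. We call $H_0=H_0(z)$ the fingerprint of $z$.

**Lemma 6.** *If the sketch $\omega$ depends only on $U_1,\dots,U_j$, then*

$$(\omega,H_j)\sim(\omega,H_j,h_j).$$

*The chain has $O(2^{m-j})$ links, and its sketches are at most $O(m-j+1)$ entries longer than $\omega$. The link descriptions are determined by $a$, $j$ and the length of $\omega$. In particular, they do not depend on $z$.*

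*Proof.* We use downward induction on $j$. For $j=m$, append $H_m\mathbf e$.

Assume the claim for some $j\ge1$. For $\beta\in\{0,1\}$ put

$$K^\beta=\sum_{u:\ u_j=\beta}z_u\,l_{j-1}(u)\,r_j(u)^\top,\qquad g^\beta=\sum_{u:\ u_j=\beta,\ u_{>j}=a_{>j}}z_u\,l_{j-1}(u).$$

These depend on neither $U_j$ nor $V_j$. Let $K$ be $K^0$ stacked above $K^1$, and define $g$ in the same way. Let $\tilde K$ be $(K^0)^\top$ stacked above $(K^1)^\top$. The definitions give

$$H_{j-1}^\top=V_j\tilde K,\qquad[H_j\mid h_j]=U_j[K\mid g],\qquad h_{j-1}=g^{a_j}.$$

For any $\omega$ that depends only on $U_1,\dots,U_{j-1}$, we therefore have

$$(\omega,H_{j-1})\sim(\omega,K)\sim(\omega,H_j)\sim(\omega,H_j,h_j)\sim(\omega,K,g).\tag{8}$$

Up to rearranging entries, the four steps are (7) for $V_j$, then (7) for $U_j$, then the induction hypothesis, then (7) for $U_j$ with $k+1$ columns.

Next append a copy of $g^{a_j}$, which gives $(\omega,h_{j-1},K,g)$. The sketch $\omega'=(\omega,h_{j-1})$ also depends only on $U_1,\dots,U_{j-1}$. So we may run (8) backwards with $\omega'$ in place of $\omega$. This ends at $(\omega,h_{j-1},H_{j-1})$, as required.

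Each level uses two recursive chains and $O(1)$ further links, and it lengthens $\omega$ by $k$ entries. This gives the stated bounds. $\square$

Taking $j=0$, for every $\omega$ that does not depend on the seed,

$$(\omega,H_0(z))\sim(\omega,z_a,H_0(z)).\tag{9}$$

### 4.3 Running the circuit

Let $z^{(t)}=(z_1,\dots,z_t,0,\dots,0)$. For a gate $t$ with inputs $a$ and $b$,

$$H_0(z^{(t-1)})\sim\big(z_a,z_b,H_0(z^{(t-1)})\big)\sim\big(z_a,z_b,H_0(z^{(t)})\big)\sim H_0(z^{(t)}).$$

The first step applies (9) twice to $z^{(t-1)}$. The last applies it twice, backwards, to $z^{(t)}$. The middle step is the relabeling

$$(\alpha,\beta,H)\mapsto\big(\alpha,\ \beta,\ H+(1-\alpha\beta)\,\mathbf e\,r_0(t)^\top\big).$$

Concatenate these chains for $t=2,\dots,n$, and finally read $z_n$ by (9). The result is a chain

$$\sigma_0=0,\quad\sigma_1,\ \dots,\quad\sigma_T=\big(z_n,H_0(z^{(n)})\big)$$

with $T=O(n^2)$ links and sketches of length $O(m)$. The link descriptions depend only on the wiring. They can be generated without evaluating any gate.

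### 4.4 The linear system

Create a row $(t,s,v)$ for each layer $0\le t\le T$, each seed $s$, and each $v$ in the alphabet of $\sigma_t$. Write $e_{t,s,v}$ for the corresponding real unit vector.

Suppose link $t$ has source layer $i$ and target layer $j$, so that $\{i,j\}=\{t-1,t\}$. For each seed $s$ and each $v$ in the source alphabet, create the column

$$A_{t,s,v}=\pm\frac1{|[s]|}\sum_{s'\in[s]}\big(e_{i,s',v}-e_{j,s',\Phi(s',v)}\big),$$

with the sign that makes its part in layer $t-1$ positive.

Finally, delete the rows $(T,s,v)$ in which the first entry of $v$ is $1$. Call the resulting real matrix $A$, and let $b=\sum_se_{0,s,0}$.

**Proposition 7.**

*(i) If $z_n=1$, there is a $0/1$ vector $f$ with $TS$ ones such that $Af=b$.*

*(ii) If $z_n=0$, there is a $0/1$ vector $y$ with $\langle b,y\rangle=S$ and $\|A^\top y\|_p\le(TS)^{1/p}\delta$.*

*Proof.* Let $y_t=\sum_se_{t,s,\sigma_t(s)}$, so that $y_0=b$.

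(i) For each link $t$ and each seed $s$, select the column with $v=\sigma_i(s)$, where $i$ is the source layer. The source is constant on classes, so the selected columns of link $t$ sum to $y_{t-1}-y_t$. The total is $y_0-y_T$, and $y_T$ is supported on deleted rows.

(ii) Let $y=\sum_ty_t$. It vanishes on the deleted rows, and $\langle b,y\rangle=S$. Fix $t$ and $s$, and put $v^*=\sigma_i(s)$. Then

$$\pm\langle A_{t,s,v},y\rangle=\mathbf 1[v=v^*]-\Pr_{s'\in[s]}\big[\Phi(s',v)=\Phi(s',v^*)\big].\tag{10}$$

There are $TS$ pairs $(t,s)$. So it suffices to show that (10), as a function of $v$, has $\ell_p$ norm at most $\delta$.

For a relabeling, (10) is identically zero.

For a hashing link, write $v=(\omega,X)$ and $v^*=(\omega^*,X^*)$. Then (10) vanishes unless $\omega=\omega^*$ and $X\ne X^*$. In that case, if $X-X^*$ has rank $r\ge1$, the absolute value of (10) is

$$\Pr_G[G(X-X^*)=0]=q^{-\ell r}.$$

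This is at most $1/q$, which settles $p=\infty$.

For finite $p$, factor $X-X^*$ through $\mathbb F^r$. This shows that there are at most $q^{r(\ell+1)+r(k+1)}\le q^{r(2\ell+2)}$ possible differences of rank $r$. Since $(p-2)\ell\ge(p-2)k\ge3$, the sum of $p$-th powers is at most

$$\sum_{r\ge1}q^{r(2\ell+2)-p\ell r}\le\sum_{r\ge1}q^{-r}\le\frac2q=\delta^p.\qquad\square$$

### 4.5 Proof of Theorem 1

Let $D$ be the number of rows of $A$, and put $\Lambda=qD$.

**Covering SDPs.** Take $p=\infty$. Work in $\mathbb R^{1+D}$, and let $e_0$ be the unit vector of the new coordinate. The covering matrices are $uu^\top$, where $u$ ranges over

$$u_0=(1,-\Lambda b/S),\qquad u_i=(0,\Lambda A_i),\qquad u'_r=(0,De_r),$$

for all columns $A_i$ and all rows $r$ of $A$. Giving each $u'_r$ the weight $1/D^2$ contributes exactly $I-e_0e_0^\top$, at cost at most $1$.

Suppose $e_0=\sum_u\lambda_uu$. Apply Lemma 4(c) and then Lemma 4(b), with $Q=e_0$ and $B=1$. They show that the weights $|\lambda_u|\cdot\|\lambda\|_1$ cover $e_0e_0^\top$. Hence

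$$\mathrm{OPT}\le\|\lambda\|_1^2+1.\tag{11}$$

If $z_n=1$, then $e_0=u_0+\sum_i(f_i/S)u_i$. So $\mathrm{OPT}\le(T+1)^2+1$.

If $z_n=0$, let $\hat y=(1,y/\Lambda)$. Then $\langle u_0,\hat y\rangle=0$, and every other $u$ satisfies $|\langle u,\hat y\rangle|\le1/q$. For any feasible $x$,

$$1\le\|\hat y\|^2\le\hat y^\top C(x)\hat y\le q^{-2}\sum_ux_u .$$

So $\mathrm{OPT}\ge q^2$.

In both cases $e_0=u_0+\sum_r(qb_r/S)u'_r$, so (11) gives $\mathrm{OPT}\le(q+1)^2+1$. Every $u$ has norm at most $2\Lambda$, and $q\le D$. Thus the width is $\mathrm{poly}(D)$.

**Regression with exponent $p>2$.** Consider

$$\mathrm{val}=\min_y\big\|\big(A^\top y,\ \langle b,y\rangle-S\big)\big\|_p .$$

If $z_n=0$, then $\mathrm{val}\le(TS)^{1/p}\delta$. If $z_n=1$, every $y$ satisfies $S=\langle f,A^\top y\rangle-(\langle b,y\rangle-S)$. Hölder's inequality then gives $\mathrm{val}\ge S/(TS+1)^{1/p'}$. The two bounds differ by a factor of at least $1/(2T\delta)$.

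**Regression with exponent $p'<2$.** Consider

$$\mathrm{val}=\min_f\big\|\big(f,\ \Lambda(Af-b)\big)\big\|_{p'} .$$

If $z_n=1$, then $\mathrm{val}\le(TS)^{1/p'}$. If $z_n=0$, every $f$ satisfies $S=\langle f,A^\top y\rangle-\langle\Lambda(Af-b),y/\Lambda\rangle$. Since $\|y/\Lambda\|_p\le1/q\le\delta$, Hölder's inequality gives $\mathrm{val}\ge S/\big(2(TS)^{1/p}\delta\big)$. Again the bounds differ by a factor of at least $1/(2T\delta)$.

**Parameters.** Choose an integer $c\ge2$ with $c/(c+1)>\nu$, and let $q$ be the least prime above $2^{m^c}$. The matrix $A$ has $q^{O(m)}$ rows and columns, and its entries are multiples of $1/S$ in $[-1,1]$. So each instance has $\log N=O(m^{c+1})$.

Since $T=O(4^m)$, each of the three gaps is $2^{\Omega(m^c)}$. For large $m$ this exceeds $4\cdot2^{(\log N)^\nu}$, so the decision threshold need only be computed within a factor of $2$.

To find the description of link $t$, step through the recursion of Lemma 6, which has depth $m$. To compute an entry of $A$, enumerate $s'\in[s]$ and evaluate $\Phi$. These tasks, and finding $q$ by trial division, take space $\mathrm{poly}(m,\log q)=\mathrm{polylog}\,n$. $\square$

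## 5. Scope

The reduction has quasi-polynomial size. It shows that the approximation problems of Theorem 1 are solvable in polylogarithmic space if and only if $\mathrm P\subseteq\mathrm{polyL}$. It does not show P-completeness under logspace reductions, and it does not rule out fast sequential algorithms. Theorem 3 treats a single budget constraint, and I do not know whether it extends to arbitrary additional packing constraints.
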